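# Loose contact embeddings in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Murphy proved that loose Legendrian embeddings are classified by their formal data. We prove the corresponding theorem for contact submanifolds of codimension two, in every contact manifold of dimension at least five, tight or not. Call such a submanifold *loose* if it contains the product of a once-stabilized transverse arc with a sufficiently large ball. Every formal class contains exactly one isotopy class of loose embeddings, and a parametric h-principle holds. Moreover, a single universal local modification makes any two formally isotopic embeddings contact isotopic.

## 1. Introduction

Legendrian and transverse knots generalize to Legendrian submanifolds and to contact submanifolds of codimension two. These are the two cases left out by Gromov's h-principles for closed isotropic and contact submanifolds. Murphy [M] found a flexible class in the first case. This paper finds one in the second.

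Contact structures are cooriented, and contact maps preserve coorientations. Throughout, $N$ is a connected contact manifold of dimension $2m+1\ge3$, and $(Y,\xi)$ is a contact manifold of dimension $2m+3$.

An embedding $f:N\to Y$ is *isocontact*, or *genuine*, if it pulls $\xi$ back to the given structure on $N$. We write $f_0\simeq f_1$ for isotopy through such embeddings. A *formal isocontact embedding* is a smooth embedding $f$ together with a homotopy of monomorphisms $F_s:TN\to f^*TY$. Here $F_0=df$, and $F_1$ pulls back the cooriented hyperplane field and its conformal symplectic structure to those of $N$.

### Previously known results

* Gromov proved the h-principle for isocontact embeddings in codimension at least four, and in codimension two for open manifolds [Gr, EM].
* Casals, Pancholi and Presas proved that every formal class in codimension two has a genuine representative [CPP].
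* The representative need not be unique. This was shown by Casals and Etnyre [CE], with further examples by Côté and Fauteux-Chapleau [CF], Zhou [Z] and Avdek [A]. Avdek also introduced a stabilization that preserves the formal class.
* Embeddings with overtwisted complement satisfy an h-principle, by Borman, Eliashberg and Murphy [BEM]; see [CP, Corollary 3.5].

To my knowledge, no uniqueness h-principle was known for closed codimension-two contact submanifolds of tight manifolds of dimension at least five, even after stabilization.

### New results

Let $V=\mathbb R_Z\times\mathbb C_\zeta$ carry the contact form $\alpha_V=dZ+\lambda_0$, where $\lambda_0=\frac12|\zeta|^2d\arg\zeta$. Let $\gamma_0=\{\zeta=0\}$ be the axis. A *long unknot* is a positively transverse embedded line in $V$ that is smoothly isotopic to $\gamma_0$ with compact support.

Fix a once-stabilized long unknot $\Gamma$, that is, one whose closure has self-linking number $-3$. Assume it differs from the axis only in a compact subset of $C=(0,1)\times\{|\zeta|<1\}$. The *chart of size $R$* is the pair
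$$\big(B_R\times C,\ B_R\times(\Gamma\cap C)\big)$$
with contact form $\lambda+\alpha_V$, where $B_R\subset\mathbb C^m$ is the open ball and $\lambda$ is the radial Liouville form.

A pair $(Y,D)$ *contains* a pair $(Y',D')$ if there is an open contact embedding $\iota:Y'\to Y$ with $\iota^{-1}(D)=D'$. In §7 we produce a constant $R_0$ that depends only on $m$ and $\Gamma$. We call $f$ **loose** if $(Y,f(N))$ contains the chart of size $R_0$.

**Theorem 1.** *Let $N$ be closed. Every formal isocontact embedding $N\to Y$ is formally isotopic to a loose one. Two loose isocontact embeddings that are formally isotopic are related by an ambient contact isotopy.*

A family $f_t$ has a *common chart* $U\subset Y$ if $f_t^{-1}(U)$ is independent of $t$, and on this set $f_t$ is genuine and independent of $t$.

**Theorem 2.** *Let $f_t$, $t\in D^k$, be a family of formal isocontact embeddings with a common loose chart, genuine for $t\in\partial D^k$. Then it is homotopic rel $\partial D^k$ to a family of genuine embeddings.*

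This also holds for noncompact $N$, with compact supports (§2.1).

A *local knot* is an isocontact embedding $\mathbb R^{2m+1}\to\mathbb R^{2m+3}$ that is standard outside a compact set. A local knot $L$ can be inserted near any point of an embedding $f$, giving $f\#L$.

**Theorem 3.** *For each $m\geq1$ there is a formally trivial local knot $\mathbb L$ such that, for all closed $N$ and all $Y$:*

1. *Genuine embeddings $f_0,f_1$ are formally isotopic if and only if $f_0\#\mathbb L\simeq f_1\#\mathbb L$.*
2. *The following are equivalent: $f$ is loose; $f\simeq f\#\mathbb L$; $f$ contains charts of every size.*

**Corollary 4.** *Let $N$ be a closed contact 3-manifold with $b_1(N)=0$. Two loose embeddings of $N$ in a contact 5-manifold are contact isotopic if and only if they are smoothly isotopic.*

Theorems 1 and 2 are the counterparts of the two main theorems of [M]. By [CE], looseness cannot be dropped. The proof does not compute $R_0$, and I do not claim that Avdek's stabilizations are loose.

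### Outline and sources of ideas

In §3 we put a formal embedding into a graphical normal form. This follows the first step of Murphy's strategy, and uses Nash–Gromov twisting and a leafwise version of the compression theorem [RS].

In §4 we solve the graphical problem using the product of a Liouville manifold with a highly stabilized arc, in the spirit of Fuchs and Tabachnikov [FT].

In §§5–6 we close this product up and remove its dependence on the problem, by passing to finite covers of a torus. Related uses of coverings are Kirby's torus trick [K], the universal models of [BEM], and the large neighbourhoods of [NP, CMP].

In §7 we show that the explicit chart above suffices.

## 2. Preliminaries

### 2.1 Conventions and quoted results

If $N$ is noncompact, embeddings are proper, and all families and homotopies agree with one fixed genuine embedding outside a compact subset of $N$. We freely use Gray stability, the neighbourhood theorems and isotopy extension, with parameters [Ge]. We also use the following results.

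**(G1)** *Let $B\subset N$ be open and nonempty. A formal family over $D^k$ that is genuine over $\partial D^k$ is homotopic rel $\partial D^k$ to a family that is genuine outside a compact subset of $B$.*

This is the parametric, relative h-principle for isocontact embeddings of open manifolds ([Gr, §3.4.3], [EM, §§12.3–12.4]). One applies it to the complement of a ball in $B$ and extends the formal homotopy over the ball.

**(G2)** *Near a submanifold of positive codimension, contact structures satisfy the parametric and relative h-principle with respect to almost contact structures* [EM, §§7.2, 10.3].

**(G3)** *Let $E$ be a finite-dimensional vector space, $B$ a manifold, and $\mathcal G\subset B\times E$ an open set. Suppose each fibre is $E$ or the complement of an affine subspace of codimension at least two, and that $\mathcal G$ has a compactly supported section. Then there is a smooth, compactly supported family of loops $v(b,\cdot):\mathbb R/\mathbb Z\to\mathcal G_b$ with mean zero.*

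This is a case of the basic lemma of convex integration ([Gr, §2.4], [EM, Chapter 17]).

**(E)** *Every formal isocontact embedding is formally isotopic, with compact support, to a genuine one.*

This is the theorem of [CPP]. Their proof applies (G1) and then deforms the remaining disc relative to its boundary (Theorems 2 and 8 in the arXiv numbering). It therefore gives the compactly supported form stated here.

**(U)** *Every long unknot is transversely isotopic, with compact support, to some $\Gamma_r$, $r\ge0$.*

Here $\Gamma_r$ consists of $r$ translates of $\Gamma$ in disjoint slabs. This is Eliashberg's classification of transverse unknots [El]. The long version follows from the closed one by normalizing an isotopy in $S^3$ near one point, using the action of $U(2)$.

### 2.2 Models

Let $(W,\lambda)$ be either $\mathbb C^m$ with its radial form or $T^*T^m$ with $p\,dq$. Write $c\cdot w$ for the Liouville scaling that multiplies $\lambda$ by $c$. Put
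$$X_W=(W\times V,\ \lambda+\alpha_V),\qquad N_W=W\times\gamma_0 .$$

A contact embedding $\varphi$ of 3-manifolds with conformal factor $c$ has a contact lift
$$\hat\varphi(w,v)=(c(v)\cdot w,\ \varphi(v)).\tag{1}$$
The same formula parametrizes $W\times\gamma$ isocontactly by $N_W$, for any long unknot $\gamma$. A contact embedding $h:N_W\to N_{W'}$ with conformal factor $c$ extends to $X_W\to X_{W'}$ by
$$(x,\zeta)\mapsto\big(h(x),\sqrt{c(x)}\,\zeta\big).\tag{2}$$

A *cylinder* is a set $[a,b]\times\{|\zeta|\le\rho\}\subset V$. *Dilations* are the maps $(w,Z,\zeta)\mapsto(\delta w,\delta^2Z,\delta\zeta)$ of $\mathbb R^{2m+3}=\mathbb C^m\times V$, and the analogous maps of $V$. They may be centred at any point of the $Z$-axis.

**Lemma 2.1.** *Let $O\subset V$ be a neighbourhood of a cylinder $K$. There is a contact embedding $\iota:V\to O$ that is the identity on $K$ and satisfies $\iota^{-1}(\gamma_0)=\gamma_0$. Likewise, every neighbourhood of $0$ in $(\mathbb R^{2m+3},\mathbb R^{2m+1})$ contains the whole pair.*

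*Proof.* Let $\delta_s$ be the expanding dilation flow centred in $K$. Cut off its Hamiltonian by a function that is compactly supported in $O$, equals $1$ near $K$, and is invariant under rotation of $\zeta$. The resulting flow $\psi_s$ preserves the axis. The maps $\psi_s\delta_{-s}$ stabilize on compact sets as $s\to\infty$, and their limit is $\iota$. The second statement has the same proof. ∎

**Lemma 2.2.** *There is a contact embedding $N_{T^*T^m}\to\mathbb R^{2m+1}$ with bounded image and bounded conformal factor.*

*Proof.* First apply $(q,p,Z)\mapsto(q,\,p/(1+Z^2),\,\arctan Z)$. Then apply
$$(q,p,Z)\mapsto\Big(q+\frac{\arctan|p|}{|p|}\,p,\ cp,\ c\Big),\qquad c=\frac{e^Z}{\sqrt{1+|p|^2}},$$
which has conformal factor $c$. The image is now bounded in $J^1T^m$. Scale it into a standard neighbourhood of a Legendrian torus in $\mathbb R^{2m+1}$. ∎

Let $e:X_{T^*T^m}\to\mathbb R^{2m+3}$ be the extension of this embedding by (2).

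A *bead* of $\Gamma_r$ is a cylinder near which $\Gamma_r$ coincides with the axis.

**Lemma 2.3.** *Let $\gamma$ be a long unknot isotopic to $\Gamma_r$, and let $G$ be an open set meeting $\gamma$. Let $b$ be a finite disjoint union of beads of $\Gamma_r$. Then some compactly supported contact isotopy of $V$ ends at a map $\varphi$ with $\varphi(\Gamma_r)=\gamma$ and $\varphi(b)\subset G$.*

*Proof.* By isotopy extension, take $\Gamma_r$ to $\gamma$ and then slide the centres of the beads along $\gamma$ into $G$. Precede this by cut-off dilations that preserve $\Gamma_r$ and shrink each bead sufficiently close to its centre. ∎

### 2.3 Connected sums

A *$W$-knot* is an isocontact embedding $N_W\to X_W$ equal to the inclusion $\mathbf 1$ outside a compact set. These are the local knots when $W=\mathbb C^m$. We call them *toric knots* when $W=T^*T^m$.

Suppose $\iota:X_W\to Y$ is a contact embedding with $\iota^{-1}(f(N))=N_W$, and $L$ is a $W$-knot. Define $f\#_\iota L$ to be $\iota L\iota^{-1}f$ on $f^{-1}(\operatorname{im}\iota)$, and $f$ elsewhere. Genuine and formal isotopies of $L$ induce genuine and formal isotopies of $f\#_\iota L$.

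For $W=\mathbb C^m$ we call $\iota$ a *flat chart*. Flat charts exist near every point, by Lemma 2.1. Dilations shrink them, and deform their germs to linear maps in the connected group $Sp(2m)\times Sp(2)\times\mathbb R_+$. Since $N$ is connected, the isotopy class of $f\#L$ is independent of the flat chart. The same holds for several disjoint charts.

Thus isotopy classes of local knots form a commutative monoid. We write $M^a$ for the $a$-fold sum of $M$.

## 3. A graphical normal form

Near $\gamma_0$ choose coordinates $(u,y,z)$ in which $\gamma_0=\{y=z=0\}$, $u=Z$ on $\gamma_0$, and the contact structure is $\ker((1+y)du+dz)$. After the lift (1), the standard structure near $N_W$ is given by
$$\alpha_{\rm st}=\lambda+(1+y)\,du+dz .$$
This change does not affect sets of the form $W\times A$ with $A\subset V$. We use these coordinates in §§3–4.

The cone over a Darboux chart at infinity is an open set $\mathbb R^{2m-1}\times\mathbb R_+\subset W$ on which
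$$\lambda=r\,(dx_1+x_2dx_3+\dots+x_{2m-2}dx_{2m-1}).$$
Put $x_{2m}=r$, $x_{2m+1}=u$ and
$$\Omega=\mathbb R^{2m-1}\times\mathbb R_+\times(0,1)\subset N_W.$$
Let $\mathcal F_j$ be the foliation of $\Omega$ tangent to $\partial_{x_1},\dots,\partial_{x_j}$.

Everything below depends smoothly on a parameter $(t,\tau)\in P=D^k\times[0,1]$, which we usually suppress. Let
$$Q=D^k\times\{0\}\ \cup\ \partial D^k\times[0,1].$$
*Off a compact set* means outside the region lying over a compact subset of $\Omega\times(P\setminus Q)$. This compact set may grow at each step.

A *deformation* is a family of contact forms $\alpha$ near $N_W$ that equals $\alpha_{\rm st}$ off a compact set. We write $\xi=\ker\alpha$.

**Proposition 3.1.** *For every deformation $\alpha$ there are embeddings $\Phi$ of a neighbourhood of $N_W$ into the domain of $\alpha$, and 1-forms $\eta$ on $W\times\mathbb R_u$, such that:*

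* *$\Phi^*\xi=\ker(\eta+(1+y)du+dz)$;*
* *$d\eta$ is nondegenerate on every $W\times\{u\}$;*
* *$\Phi=\mathrm{id}$ and $\eta=\lambda$, except over a compact subset of $W\times(0,1)\times(P\setminus Q)$.*

A *move* replaces $\alpha$ by $c\,\Phi^*\alpha$. Here $c>0$, the map $\Phi$ embeds a neighbourhood of $N_W$ into the domain of $\alpha$, and $c=1$ and $\Phi=\mathrm{id}$ off a compact set. The map $\Phi$ need not preserve $N_W$.

**Extension principle.** *Suppose a fibre bundle over $\Omega\times P$ has a section given off a compact set. Then it has a global section that agrees with the given one off a larger compact set.*

Indeed, for a suitable cutoff $\beta$ compactly supported in $\Omega\times(P\setminus Q)$, the map $(x,t,\tau)\mapsto(x,t,(1-\beta)\tau)$ misses the given compact set. Transport the section along the linear homotopy from this map to the identity.

Apply this principle to normal framings. It shows that a family of embeddings of $N_W$ into the domain of $\alpha$, equal to the inclusion off a compact set, extends to a move.

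For even $j\le2m$, consider the condition

$(C_j)$: *either $j=0$, or $\alpha$ is a contact form on each leaf of $\mathcal F_{j-1}$.*

We will reach $(C_{2m})$ by induction. The symbol $\perp$ denotes the symplectic orthogonal in $\xi$.

**Lemma 3.2.** *Assume $(C_j)$. After a move preserving $(C_j)$, the function $x_{j+1}|_\Omega$ has an extension $g$ near $\Omega$ such that $dg|_\xi\neq0$ and the line field $\chi=(\xi\cap\ker dg)^\perp$ is nowhere tangent to $\mathcal F_j$. If $j=2m$, then $g=u$ off a compact set.*

*Proof.* By $(C_j)$, the spaces $\mathcal K=(T\mathcal F_j\cap\xi)^\perp$ form a vector bundle. It meets $T\mathcal F_j$ in a line bundle, or in zero if $j=0$. Off a compact set, $n=\partial_u-\partial_z$ is a section of $\mathcal K$ transverse to $\Omega$. By the extension principle, extend it to a section $n$ of $\mathcal K\setminus T\mathcal F_j$. We will make $n$ transverse to $\Omega$ everywhere.

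Let $E$ be the span of the last $2m+3-j$ of the coordinate directions $x_1,\dots,x_{2m+1},y,z$. Let $\bar n\ne0$ be the projection of $n$ to $E$, and let $\Pi_0=\{y=z=0\}\subset E$. The extension principle gives a map $A$ to $SL(E)$, equal to $I$ off a compact set, with $\bar n\notin A\Pi_0$.

Subdividing the homotopy $A_{t,s\tau}$, $s\in[0,1]$, writes $A$ as a product of maps close to $I$. Nilpotent rank-one matrices span $\mathfrak{sl}(E)$. Hence $A=A_1\cdots A_l$, where each factor has the form $I+b\,v_0\otimes\epsilon$. Here $v_0\in E$ and $\epsilon\in E^*$ are constant, $\epsilon(v_0)=0$, and the function $b$ has compact support.

We remove the factors one at a time. Write $A_1=I+b\,v_0\otimes\epsilon$ and $\Pi=A_2\cdots A_l\Pi_0$. Consider the set
$$\{v\in\ker\epsilon:\ \bar n\notin(I+v\otimes\epsilon)\Pi\}=\{v\in\ker\epsilon:\ \bar n-\epsilon(\bar n)v\notin\Pi\}.$$
It contains $bv_0$. If $\epsilon(\bar n)=0$, it is therefore all of $\ker\epsilon$. Otherwise its complement is empty or an affine subspace of codimension two. So (G3) gives mean-zero loops $v(x,\cdot)$ in these sets.

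Extend the loops independently of $y$ and $z$. For large $\nu$, put
$$\Phi(x)=x+\frac1\nu\int_0^{\nu\epsilon(x)}v(x,\theta)\,d\theta .$$
This map preserves the function $\epsilon$ and is $C^1$-close to the identity on each of its level sets. It is therefore an embedding. Also
$$d\Phi=I+v\otimes\epsilon+O(1/\nu),$$
and $I+v\otimes\epsilon$ is the identity on $T\mathcal F_j$. Hence this move preserves $(C_j)$.

The vector $(I+v\otimes\epsilon)^{-1}n$ is $O(1/\nu)$-close to the new bundle $\mathcal K$. Its projection to $E$ stays away from $\Pi$, uniformly in $\nu$. Projecting it to the new $\mathcal K$ gives a new $n$ with $\bar n\notin A_2\cdots A_l\Pi_0$.

After $l$ steps, $n$ is transverse to $\Omega$. Extend $x_{j+1}$ to a function $g$ with $dg(n)=1$. When $j=2m$ we can take $g=u$ off a compact set. If $\chi$ were tangent to $\mathcal F_j$ at some point, then $\mathcal K\subset\chi^\perp\subset\ker dg$ there, contradicting $dg(n)=1$. ∎

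The field $\chi$ is the characteristic line field of the level sets of $g$. A hypersurface in a level set that is transverse to $\chi$ is contact.

**Lemma 3.3.** *In the situation of Lemma 3.2, let $j\le2m-2$. Let $\beta$ be the restriction of $\alpha$ to the leaves of $\mathcal F_{j+1}$, and let $b$ be a compactly supported function. There is a move that replaces $\beta$ by*
$$\beta+(b+\varepsilon)\,dx_{j+1},$$
*where $\varepsilon$ is supported in a fixed compact set and is arbitrarily $C^1$-small along the leaves of $\mathcal F_j$.*

*Proof.* Work over a large compact box in $\Omega$. Let $F$ be a leaf of $\mathcal F_j$. Inside the level set of $g$ containing $F$, thicken $F$ to a hypersurface $D$ transverse to $\chi$. Then $D$ is contact, of dimension $2m+1$.

Inside $D$, thicken $F$ to a contact submanifold $F'$ of dimension $j+1$. For $j>0$, use a direction in $\xi\cap TD$ that pairs positively with the characteristic direction of $F$. For $j=0$, use a direction on which $\alpha>0$. All these choices can be made smoothly in the leaf and the parameters.

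The symplectic normal bundle of $F'$ in $D$ has rank at least two. It is trivial over the box times $P$. The neighbourhood theorem therefore gives a smooth map $\Xi(x,\zeta)$, defined for small $\zeta\in\mathbb C$, such that
$$\Xi(x,0)=x,\qquad g(\Xi(x,\zeta))=x_{j+1},$$
and $\Xi^*\alpha$ is a positive multiple of $\alpha|_F+\lambda_0$ on each $F\times D^2$. Consequently, on the product of a leaf of $\mathcal F_{j+1}$ with $D^2$,
$$\Xi^*\alpha=c\,(\beta+\lambda_0+H\,dx_{j+1}),\qquad c>0,\quad H(x,0)=0 .$$

For a compactly supported real function $a$, put
$$f(x)=\Xi\big(x,\ \sqrt{2/\nu}\;a(x)\,e^{\pm i\nu x_{j+1}}\big).$$
On each level set of $x_{j+1}$ the exponential is constant, so there $f$ is uniformly $C^1$-close to the inclusion for large $\nu$. Since $g\circ f=x_{j+1}$, the map $f$ is an embedding.

On the leaves of $\mathcal F_{j+1}$ we have
$$f^*\alpha=c\,\big(\beta+(\pm a^2+\varepsilon)\,dx_{j+1}\big),$$
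where $\varepsilon$ and its derivatives along $\mathcal F_j$ are $O(\nu^{-1/2})$. Extend $f$ to a move, and divide by $c$.

The leaves of $\mathcal F_j$ have moved by a $C^1$-small amount. So $(C_j)$ and the conclusion of Lemma 3.2 persist for the pulled-back function $g$, and the construction can be repeated. Write $b=a_+^2-a_-^2$ with $a_\pm=(\rho\pm b)/2$, where $\rho$ is a cutoff equal to $1$ on the support of $b$. Apply the construction once with each sign. ∎

**Lemma 3.4.** *If $(C_j)$ holds and $j\le2m-2$, then $(C_{j+2})$ holds after a move.*

*Proof.* Apply Lemma 3.2. The function $r$ is constant on the leaves of $\mathcal F_{j+1}$, so we may divide $\beta$ by it. It suffices to find a compactly supported $b$ for which $\beta+b\,dx_{j+1}$ is contact. As the formula below shows, this is an open condition on $b$ and its first derivatives along $\mathcal F_j$, so Lemma 3.3 then applies.

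For $j=0$, take $b=1-\beta(\partial_{x_1})$.

For $j=2i>0$, let $\sigma=\beta|_{\mathcal F_j}$. By $(C_j)$, the form $\mu=\sigma\wedge d\sigma^{i-1}\wedge dx_j$ is a volume form on the leaves of $\mathcal F_j$. Define a vector field $\ell$ on these leaves by
$$\sigma\wedge d\sigma^{i-1}\wedge db=\ell(b)\,\mu.$$
Then $\ell(x_j)=1$. For $\beta_b=\beta+b\,dx_{j+1}$ we have
$$\beta_b\wedge d\beta_b^{\,i}=i\,\big(\theta+\kappa b+\ell(b)\big)\,\mu\wedge dx_{j+1},$$
with functions $\theta$ and $\kappa$ independent of $b$. Off a compact set, $\theta=1$, $\kappa=0$ and $\ell=\partial_{x_j}$.

Solve $\ell(b_0)+\kappa b_0=1-\theta$ with $b_0=0$ for $x_j\ll0$. The solution is bounded, is independent of $x_j$ for $x_j\gg0$, and has compact support in the remaining variables. Cut it off for large $x_j$ by a function $\rho(x_j)$ with $|\rho'b_0|<1/2$. Then $b=\rho b_0$ works. ∎

*Proof of Proposition 3.1.* Achieve $(C_{2m})$ by Lemma 3.4. Then apply Lemma 3.2 with $j=2m$, and extend $g$ by $u$ outside $\Omega$.

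We first rescale $\alpha$ so that $d\alpha$ is nondegenerate on each $W\times\{u\}$. With $\sigma=\alpha|_{W\times\{u\}}$,
$$d(e^\psi\sigma)^m=e^{m\psi}\big(d\sigma^m+m\,d\psi\wedge\sigma\wedge d\sigma^{m-1}\big).\tag{3}$$
By $(C_{2m})$ and continuity, $dr\wedge\sigma\wedge d\sigma^{m-1}>0$ on $\Omega$.

Choose a function $\hat r$ on $W$ that is homogeneous of degree one for Liouville scaling, is positive away from the origin or zero section, and equals $r$ near the compact set where $\alpha\neq\alpha_{\rm st}$. Take
$$\psi=c\,\rho(u,t,\tau)\,\psi_0(\hat r).$$
Here $\rho\geq 0$ is a cutoff equal to $1$ over that compact set. The function $\psi_0$ is nondecreasing, is constant near $0$, vanishes near infinity, and has positive derivative over that compact set. For large $c$, the form (3) is positive on the compact set. Elsewhere $\sigma=\lambda$, so the first term of (3) is positive and the second is nonnegative.

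Replace $\alpha$ by $e^\psi\alpha$, and write $\lambda_u=\alpha|_{W\times\{u\}}$.

The field $\chi$ is nowhere tangent to $N_W$. Choose a hypersurface $\Sigma\supset N_W$ transverse to $\chi$, equal to $\{y=0\}$ outside a compact region. Each $\Sigma\cap\{g=u\}$ is contact, and its Reeb field is transverse to $W\times\{u\}$. The Reeb flow gives coordinates $(w,z)$ on it in which $\alpha=\lambda_u+dz$.

Extend $w$ and $z$ to be constant along $\chi$, and rename $g$ as $u$. The flow of $\chi$ preserves $\xi\cap\ker du$ in each level set. Hence a positive multiple of $\alpha$ equals
$$\lambda_u+dz+(1+y')\,du$$
for some function $y'$. The contact condition says that $(w,u,y',z)$ are coordinates near $N_W$. In them, $N_W=\{z=0,\ y'=h(w,u)\}$ for some function $h$. Put $y=y'-h$ and $\eta=\lambda_u+h\,du$. ∎

## 4. Solving the graphical problem

**Proposition 4.1.** *Let $O\subset V$ be a neighbourhood of the axis, and let $\alpha_{t,\tau}$ be a deformation defined on $W\times O$. There exist*

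* *an open neighbourhood $O'\subset O$ of the axis, and a cylinder $K\subset O'\cap\{Z<4\}$,*
* *a long unknot $\gamma$ that differs from the axis only in $K$, and an open set $G\subset K$ meeting $\gamma$,*
* *a compact set $W_0\subset W$,*

*with the following property. Let $L:N_W\to X_W$ be an isocontact embedding whose image lies in $W\times O'$ and coincides with $W\times\gamma$ in $W_0\times(V\setminus G)$. Then there are isocontact embeddings*
$$L_{t,\tau}:N_W\to(W\times O,\ker\alpha_{t,\tau})$$
*that equal $L$ for $(t,\tau)\in Q$ and outside a compact subset of $N_W$.*

*Proof.* By Proposition 3.1, after shrinking $O$ we may assume that $\alpha=\eta+(1+y)du+dz$. Choose $O'$ so that its part over $0\le u\le1$ is relatively compact in $O$. Choose a thin cylinder $K=[-1,3]\times D^2\subset O'$.

Let $\mathsf v$ be the vector field on $W\times\mathbb R_u$ with $\iota_{\mathsf v}d\eta=0$ and $du(\mathsf v)=1$. Choose $c$ with $|\eta(\mathsf v)|\le c$. Choose $\delta>0$ such that $\eta=\lambda$ for $u\notin[2\delta,1-2\delta]$.

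Take many short, evenly spaced, disjoint closed intervals $I_i\subset(0,1)$, of total length about $1/2$. Choose functions $\phi(u)$ and $z_0(u)$ such that:

* $\phi(u)-u$ and $z_0(u)$ are supported in $(0,1)$ and are uniformly small;
* $0\le\phi'\le3$, and $\phi$ is constant near each $I_i$;
* outside the interiors of the $I_i$ we have $z_0'\ge0$, and $z_0'\ge3c$ if also $u\in[\delta,1-\delta]$.

This is possible because $z_0$ may decrease freely inside the $I_i$. Both functions in the first condition become arbitrarily small as the subdivision is refined.

The field $\tilde{\mathsf v}=\mathsf v-\eta(\mathsf v)\partial_z$ is annihilated by $\eta+dz$ and by its differential. Define $\Theta(w,u,y,z)$ by flowing along $\tilde{\mathsf v}$ for time $u-\phi(u)$, starting from $(w,\phi(u),y,z)$.

Then $\Theta$ is a diffeomorphism preserving $u$ and $y$. It is $C^0$-close to the identity, so it maps $W\times O'$ into $W\times O$. It satisfies
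$$\Theta^*\alpha=\phi^*\eta+(1+y)\,du+dz .$$
Moreover, $\Theta=\mathrm{id}$ and $\Theta^*\alpha=\alpha_{\rm st}$ for parameters in $Q$, and also outside $W_0\times\{0\le u\le1\}$ for a sufficiently large compact set $W_0$.

The curve $\{y=0,\ z=z_0(u)\}$ is positively transverse except inside the $I_i$. There, replace it by a $C^0$-close positively transverse arc that is smoothly isotopic to it rel ends [Ge, §3.3]. This gives a long unknot $\gamma$ that differs from the axis only in $K$.

We claim that $W\times\gamma$ is a contact submanifold for every $\Theta^*\alpha_{t,\tau}$. Parametrize $\gamma$ by $s$. The differential of the restricted form is nondegenerate on each $W\times\{s\}$. On the vector spanning its kernel with $ds=1$, the form takes the value
$$\dot z+(1+y)\dot u+\phi'(u)\,\dot u\,\eta(\mathsf v),$$
where $\eta(\mathsf v)$ is evaluated at $(w,\phi(u))$. On the replaced arcs $\phi'=0$, so this is positive by transversality. Elsewhere we may take $s=u$, and it equals $1+z_0'+\phi'\eta(\mathsf v)\ge1$. This proves the claim.

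Let $G$ be a small neighbourhood of $(2,0)\in V$. For $L$ as in the statement, all the forms $L^*\Theta^*\alpha_{t,\tau}$ are contact. They define the standard structure for parameters in $Q$ and outside a compact set. Gray stability in $\tau$ gives compactly supported diffeomorphisms $h_{t,\tau}$ such that $L_{t,\tau}=\Theta\circ L\circ h_{t,\tau}$ has the required properties. ∎

## 5. Closing up the product

The submanifold $W\times\gamma$ is not standard at infinity. We now construct compactly supported substitutes for it, all built from a single toric knot.

**Lemma 5.1.** *For either $W$ and any compact $W_0\subset W$, there are a formally trivial $W$-knot $S$ and a cylinder $b\subset\{Z>1\}$ such that the image of $S$ coincides with $W\times\Gamma$ in $W_0\times(V\setminus b)$.*

*Proof.* Enlarge $W_0$ to a ball or disc bundle, and put $A=W_0\times\{Z\le1\}$.

Choose a smooth isotopy $\varphi_s$ of $V$, compactly supported in $\{0<Z<1\}$, that takes the axis to $\Gamma$. Lift it to $(w,v)\mapsto(c_s(v)\cdot w,\varphi_s(v))$. Choose the positive functions $c_s$ so that $c_0=1$, each $c_s$ equals $1$ outside a compact subset of $\{0<Z<1\}$, and the final map is isocontact on $N_W$. Cut off the generating vector field far outside $W_0$.

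This gives a compactly supported smooth isotopy from $\mathbf 1$ to an embedding $f$. Its image coincides with $W\times\Gamma$ near $W_0\times V$, and $f$ is isocontact near $A'=f^{-1}(A)$.

Lift the smooth isotopy to a compactly supported formal one, constant near $\{Z\le0\}$. Near $A'$, the resulting formal structure on $f$ agrees with the genuine one on $\{Z\le0\}$. The set $A'$ deformation retracts onto $A'\cap\{Z\le0\}$. So a compactly supported homotopy makes the formal structure genuine near all of $A'$.

Now apply (E) to $f:N_W\setminus A'\to X_W\setminus A$, and call the result $S$. Over $W_0$, its image differs from $W\times\Gamma$ only in a compact subset of $\{Z>1\}$. Choose $b$ to contain the projection of this compact set. ∎

From now on, $S$ denotes one fixed toric knot given by Lemma 5.1 for $W_0=\{|p|\le1\}$.

**Lemma 5.2.** *Let $W=T^*T^m$, and let $O',K,\gamma,G,W_0$ be as in Proposition 4.1. There is a toric knot $L$ that is formally trivial within $W\times O'$ and whose image coincides with $W\times\gamma$ in $W_0\times(V\setminus G)$.*

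*If $M$ is a local knot with $S\#M\simeq\mathbf 1\#M$, then $L$ can be chosen so that $L\#M^a\simeq\mathbf 1\#M^a$ for some $a$.*

*Proof.* By (U), $\gamma$ is isotopic to some $\Gamma_r$. We proceed in four steps.

1. Insert $r$ widely separated $Z$-translates of $S$ into $\mathbf 1$. The resulting knot $L$ is formally trivial. If $M$ is given and the translates are far enough apart, then $L\#M^r\simeq\mathbf 1\#M^r$. Near $\{p=0\}$, its image coincides with $W\times\Gamma_r$, except over $r$ beads.

2. Lift the isotopy of Lemma 2.3 by (1), cut off its Hamiltonian at large $|p|$, and apply it to $L$. Near $\{p=0\}$, the image now coincides with $W\times\gamma$, except over a compact subset of $G$.

3. Let $\iota:V\to O'$ be given by Lemma 2.1, and replace $L$ by $\mathbf 1\#_{\hat\iota}L$. The preceding properties persist, and $L$ is now formally trivial within $W\times O'$. By compactness, its image coincides with $W\times\gamma$ in $\{|p|\le\delta\}\times(V\setminus G)$ for some $\delta>0$.

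4. Lift $L$ and all the isotopies along the contact covering
$$(q,p,v)\mapsto(\nu q,\ p/\nu,\ v),\qquad\nu\in\mathbb N .$$
The region $|p|\le\delta$ becomes $|p|\le\nu\delta$, which contains $W_0$ for large $\nu$. Flat charts are simply connected, so each summand $M$ lifts to $\nu^m$ disjoint summands, each again equal to $M$. Thus the last assertion holds with $a=r\nu^m$. ∎

## 6. The absorbing knot

**Proposition 6.1.** *Let $f_t$, $t\in D^k$, be a formal family that is genuine over $\partial D^k$ and has a common flat chart $\iota$. Then there exist a local knot $L$, a formal isotopy $\theta$ from $\mathbf 1$ to $L$, and a homotopy from $(f_t)$ to a genuine family whose restriction over $\partial D^k$ is $f_t\#_\iota\theta$.*

*If $M$ is a local knot with $S\#M\simeq\mathbf 1\#M$, we can also arrange that $L\#M^a\simeq M^a$ for some $a$.*

*Proof.* Let $W=T^*T^m$. Use $\iota e$ to regard $\Omega\subset N_W$ as open subsets of $N$.

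*Step 1: localize.* By (G1), make the family genuine outside a compact subset of $\Omega$. The symplectic normal bundle has a constant framing on the common chart. Transport this framing along the homotopy.

The framing and the formal data give tubular neighbourhoods
$$j_t:W\times O\to Y,\qquad O=\{|\zeta|<\varepsilon\},$$
extending $f_t$. They also extend $F_{s,t}$ to isomorphisms of the full tangent spaces, so that $j_t$ is a formal isocontact embedding of codimension zero. By the neighbourhood theorem, we may take $j_t$ to be genuine off a compact set and equal to $\iota e$ for $t\in\partial D^k$.

Although $W$ is noncompact, a single $\varepsilon$ suffices. To see this, construct the tubular neighbourhoods over a compact ball in $\mathbb R^{2m+1}$ containing $e(N_W)$. Then compose with $e$, whose conformal factor is bounded by Lemma 2.2. For small $\varepsilon$, the image of $j_t$ misses $f_t(N\setminus N_W)$.

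*Step 2: obtain a deformation.* Pulling back $\xi$ by these isomorphisms gives a path of almost contact structures from the standard structure to $j_t^*\xi$. By (G2), after shrinking $O$, deform this path rel ends to a path of contact structures $\ker\alpha_{t,\tau}$. After reparametrizing near $Q$, this is a deformation in the sense of §3.

Lift the homotopy of paths to the bundle isomorphisms. This makes
$$j_t:(W\times O,\ker\alpha_{t,\tau})\to Y$$
a formal isocontact embedding, continuously in $\tau$. It is genuine for $\tau=1$, for $t\in\partial D^k$, and off a compact set.

*Step 3: solve.* Apply Proposition 4.1 to this deformation and to the toric knot $L'$ provided by Lemma 5.2. We obtain embeddings $L'_{t,\tau}$.

On $N_W$, first deform $f_t=j_t\circ\mathbf 1$ to $j_t\circ L'$, using the formal triviality of $L'$ in $W\times O'$. Then deform through $j_t\circ L'_{t,\tau}$. Keep $f_t$ fixed on the rest of $N$. All these maps are formal isocontact embeddings, and they are genuine at $\tau=1$.

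Over $\partial D^k$ the second stage is constant. So the proposition holds with $L=\mathbf 1\#_eL'$. Its last assertion follows from that of Lemma 5.2. ∎

Apply Proposition 6.1 to a formal isotopy from $\mathbf 1$ to $S$, using a flat chart outside its support. We obtain a formally trivial local knot $M$ with
$$S\#M\simeq\mathbf 1\#M .$$
Fix this $M$. Apply the proposition again, now to a formal isotopy from $\mathbf 1$ to $M$. We obtain $L$ and $a$ with $M\#L\simeq L$ and $L\#M^a\simeq M^a$. Therefore
$$M^{a+1}\simeq M\#L\#M^a\simeq L\#M^a\simeq M^a .$$

**Define $\mathbb L=M^a$.** It is formally trivial, and $M^b\simeq\mathbb L$ for all $b\ge a$. In particular $\mathbb L\#\mathbb L\simeq\mathbb L$. In every application of Proposition 6.1 we can now arrange that
$$\mathbb L\#L\simeq\mathbb L.\tag{4}$$

We say that a pair *contains $\mathbb L$* if it contains $(\mathbb R^{2m+3},\operatorname{im}\mathbb L)$. An embedding containing $\mathbb L$ has the form $f'\#\mathbb L$.

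**Proposition 6.2.** *Theorem 2 holds for families with a common chart that contains $\mathbb L$.*

*Proof.* Choose a flat chart inside the given copy of $(\mathbb R^{2m+3},\operatorname{im}\mathbb L)$, and apply Proposition 6.1. Continue the resulting homotopy through genuine families, performing the isotopy (4) over $\partial D^k$ and extending it by a collar.

Over $\partial D^k$, the total homotopy consists of inserting one fixed loop $\omega$ of formal local knots, based at $\mathbb L$. Because the chart is common to the original family, this loop can be inserted in $f_t$ for every $t\in D^k$.

Precede the homotopy by the insertion of $\omega^{-1}$. Its restriction over $\partial D^k$ is then $\omega^{-1}\omega$, which contracts. Hence the homotopy can be made stationary over $\partial D^k$. ∎

## 7. The explicit chart and the main theorems

In this section $W=\mathbb C^m$.

**Lemma 7.1.** *For some long unknot $\gamma$, a bounded part of $(X_W,W\times\gamma)$ contains $\mathbb L$.*

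*Proof.* Translate $\mathbb L$, together with a formal isotopy $f_t$ from $\mathbf 1$ to $\mathbb L$, into $\{Z>5\}$.

Perform Steps 1 and 2 of Proposition 6.1 with $N=N_W$ and $Y=X_W$, without using $\iota e$. The tubular neighbourhoods $j_t$ can be taken to be the identity outside a compact set, so a uniform $\varepsilon$ again exists. For $t=0,1$ they are contact, and we take them to be the identity over $\{Z<4\}$.

Apply Proposition 4.1, with $L$ the parametrization of $W\times\gamma$ itself. Then $j_t\circ L_{t,1}$ is a compactly supported genuine isotopy from $L$ to $L\#\mathbb L$. By isotopy extension, $(X_W,W\times\gamma)$ contains $\mathbb L$. The flat chart defining the sum can be chosen with bounded image, which gives the claim. ∎

**Lemma 7.2.** *For any long unknot $\gamma$, the pair $(X_W,W\times\Gamma)$ contains every bounded part of $(X_W,W\times\gamma)$.*

*Proof.* Suppose $\gamma$ is isotopic to $\Gamma_r$. If $r=0$, use a flat chart. Otherwise choose distinct points $w_1,\dots,w_r\in W$. Choose a compactly supported function $F$ such that, near each $w_i$, the form $\lambda+dF$ is the radial form centred at $w_i$.

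Let $\Gamma^\delta$ be $\Gamma$ dilated by $\delta$. The submanifolds
$$D_s=\{(w,\ Z+sF(w),\ \zeta):\ w\in W,\ (Z,\zeta)\in\Gamma^\delta\},\qquad s\in[0,1],$$
are contact, and they agree outside a compact set. Hence $(X_W,D_1)$ is contactomorphic to $(X_W,W\times\Gamma)$.

Over a neighbourhood of $w_i$, a Heisenberg translation carries $D_1$ to $W\times(\Gamma^\delta+(i,0))$ over a neighbourhood of $0$. Choose a compactly supported contactomorphism of $N_W$ that agrees with these translations near the points $(w_i,F(w_i))$. It does not depend on $\delta$. Extend it by (2) and apply it to $D_1$.

There are constants $\varepsilon,\rho>0$ such that, for all small $\delta$, the resulting submanifold

* lies in $\{|\zeta|\le\rho\delta\}$,
* coincides with $N_W$ for $|Z|\ge\rho$,
* coincides with $W\times(\Gamma^\delta+(i,0))$ in $\{|w|\le\varepsilon,\ |Z-i|\le\varepsilon\}$, for each $i$.

Dilate by $1/\delta$. Then apply the contactomorphism
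$$(w,Z,\zeta)\mapsto\big(\sqrt{\psi'(Z)}\,w,\ \psi(Z),\ \sqrt{\psi'(Z)}\,\zeta\big).$$
Here $\psi$ is a diffeomorphism of $\mathbb R$ with $0<\psi'\le1$. We choose it to translate $[i\delta^{-2}-1,\ i\delta^{-2}+2]$ onto $[4i-1,4i+2]$ for each $i$, and to map $[-\rho\delta^{-2},\rho\delta^{-2}]$ into $[2,4r+3]$.

The submanifold now coincides with $W\times\Gamma_r$ in $B_{\varepsilon/\delta}\times(V\setminus b)$, where
$$b=\bigcup_{i=0}^r\,[4i+2,4i+3]\times\{|\zeta|\le\rho\}.$$
Both $\Gamma_r$ and the beads $b$ are independent of $\delta$.

Apply the lift (1) of the map in Lemma 2.3, with $G$ outside the projection of the given bounded part. Its conformal factor is bounded below, independently of $\delta$. Taking $\delta$ small finishes the proof. ∎

**Definition of $R_0$.** By Lemmas 7.1 and 7.2, a bounded part of $(X_W,W\times\Gamma)$ contains $\mathbb L$. By Lemma 2.1, the pair $(C,\Gamma\cap C)$ contains $(V,\Gamma)$. Lifting this embedding by (1), we find a finite $R_0$ such that

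*the chart of size $R_0$ contains $\mathbb L$.*

*Proof of Theorem 2.* This now follows from Proposition 6.2. ∎

*Proof of Theorem 3.* (1) If $f_0\#\mathbb L\simeq f_1\#\mathbb L$, then $f_0$ and $f_1$ are formally isotopic, because $\mathbb L$ is formally trivial.

Conversely, let $f_t$ be a formal isotopy. By (G1), we may assume it is genuine near some point of $N$. Choose a path of small flat charts $\iota_t$ there. By isotopy extension we may assume $\iota_t=\Psi_t\iota_0$ for an ambient contact isotopy $\Psi_t$. The family $\Psi_t^{-1}(f_t\#_{\iota_t}\mathbb L)$ has a common chart containing $\mathbb L$. Proposition 6.2 gives
$$f_0\#\mathbb L\simeq\Psi_1^{-1}(f_1\#\mathbb L)\simeq f_1\#\mathbb L .$$

(2) If $f$ is loose, then
$$f=f'\#\mathbb L\simeq f'\#\mathbb L\#\mathbb L\simeq f\#\mathbb L.$$

Next suppose $f\simeq f\#\mathbb L$. For each $R$, Lemma 5.1 gives a formally trivial local knot $S_R$ containing the chart of size $R$. By part (1),
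$$f\simeq f\#\mathbb L\simeq f\#S_R\#\mathbb L.$$
So $f$ contains charts of every size. Finally, an embedding that contains charts of every size is loose by definition. ∎

*Proof of Theorem 1.* By (E), each formal class contains a genuine embedding $f$. The embedding $f\#\mathbb L$ lies in the same formal class. It is loose by Theorem 3(2), since $\mathbb L\#\mathbb L\simeq\mathbb L$.

If $f_0$ and $f_1$ are loose and formally isotopic, Theorem 3 gives
$$f_0\simeq f_0\#\mathbb L\simeq f_1\#\mathbb L\simeq f_1 .$$
Isotopy extension makes this isotopy ambient. ∎

*Proof of Corollary 4.* A smooth isotopy lifts to a formal one. So by Theorem 1, it suffices to show that any two formal structures on the same smooth embedding are homotopic.

Formal structures are sections of a bundle over $N$ whose fibre is the homotopy fibre of $U(2)/U(1)\to SO(5)/SO(2)$. This is the loop space of $SO(5)/U(2)\cong\mathbb{CP}^3$. It is connected, with $\pi_1=\mathbb Z$ and $\pi_2=\pi_3=0$. The coefficients are untwisted because the structure group is connected. The only obstruction to a homotopy of sections therefore lies in $H^1(N;\mathbb Z)=0$. ∎
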